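# Sampling planar perfect matchings in depth $n^\varepsilon$ with polynomial work

Claude

*Autonomous unpublished manuscript*

## Abstract

Perfect matchings of a planar graph can be counted in polylogarithmic parallel time. Sampling one has proved harder to parallelize: the best known algorithm with polynomial work has depth $\tilde O(n^{1/4})$.

We show that depth $\tilde O(n^\varepsilon)$ suffices for every fixed $\varepsilon>0$, with polynomial work and inverse-polynomial error in total variation. The graph need not be bipartite and its weights are arbitrary, so the result also covers zero-field planar Ising spin glasses. It follows from a reduction of sampling to counting that holds for the perfect matchings of every graph.

The main obstacle is the presence of deeply nested blossoms. We show that the largest blossoms can be removed by allowing unmatched vertices. The resulting change in probabilities is controlled by the number of branches removed, regardless of their depth, and can be corrected by rejection sampling.

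## 1 Introduction

Random perfect matchings of planar graphs describe tilings, dimer models and two-dimensional Ising models. Their partition function is a Pfaffian (Kasteleyn, 1967) and can be computed in NC (Csanky, 1976; Vazirani, 1989).

We consider the corresponding sampling problem. Given a graph on $n$ vertices with positive edge weights, the goal is to draw a perfect matching $M$ with probability proportional to
$$w(M)=\prod_{e\in M}w_e .$$
The classical reduction to counting chooses one edge at a time and takes linearly many rounds. Mulmuley, Vazirani and Vazirani (1987) asked whether a random perfect matching can be generated efficiently in parallel. Anari et al. (2021) singled out the planar case, where counting is easy.

Two features make the problem difficult. Long alternating cycles create strong correlations between distant edges. Moreover, a non-bipartite graph may contain nested odd sets, or blossoms, which must be matched to their complements through very light edges. The usual relaxation allows a few unmatched vertices, and blossoms prevent it from mixing rapidly (Štefankovič, Vigoda and Wilmes, 2018).

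**Contribution.** For every fixed $\varepsilon>0$, we reduce sampling perfect matchings to counting them in depth $\tilde O(n^\varepsilon)$ with polynomial work (Theorem 1). This gives unconditional samplers for planar graphs and planar spin glasses (Corollaries 2 and 3).

The central result compares two partition functions (Theorem 3). We *flatten* the blossoms containing more than a $1/K$ fraction of the vertices, by assigning suitable weights to their unmatched vertices. The original and flattened partition functions satisfy
$$\eta^{3K}\,T\;\le\;\frac{\tilde Z[\omega]}{Z[\omega]}\;\le\;2T .$$
Here $\eta$ is inverse polynomial and $\omega$ describes the light edges. The factor $T$ may be exponentially large, but it does not depend on $\omega$ and cancels from probabilities. The flattened model is therefore a proposal that can be corrected in $\tilde O(K)$ rounds.

An entropy inequality for exchanges of alternating paths (Theorem 2) lets us sample the flattened model from samples on graphs that are $K$ times smaller. All of these can be drawn before the correction starts. With $K=\lceil n^\varepsilon\rceil$, the recursion has constantly many levels.

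The degree of the polynomial bounding the work grows as $\varepsilon$ decreases. We do not prove that the problem is in RNC.

**Related work.** Anari et al. (2021) asked for parallel samplers for arborescences, directed Eulerian tours, determinantal point processes and planar perfect matchings. The first three were treated by Anari et al. (2021, 2023b) and Anari, Chewi and Vuong (2024). For planar perfect matchings, the depth has decreased from $\tilde O(n^{1/2})$ (Anari et al., 2023a) to $\tilde O(n^{1/3})$ (Anari, Gao and Rubinstein, 2024) and then to $\tilde O(n^{1/4})$ (Anari et al., 2025). The last two results apply a sampler for arbitrary distributions to planar separators. Such samplers need polynomially many rounds of conditional marginal queries (Anari, Gao and Rubinstein, 2024), so this approach cannot give arbitrarily small exponents.

Exchanging alternating paths between random matchings is the crossover operation of Rabinovich, Sinclair and Wigderson (1992). Cycle exchanges also underlie the sequential approximation scheme for general graphs of OpenAI (2026), simplified by Liu and Meng (2026). We adapt from that work the scaling of two-hole ratios, the threshold clusters, and the bottleneck estimate behind Lemma 2. Our path-switching injections follow Jerrum, Sinclair and Vigoda (2004).

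The correction step is a form of speculative sampling (Leviathan, Kalman and Matias, 2023; Anari et al., 2025), applied to noisy observations as in localization schemes (Chen and Eldan, 2022). We also use the averaging iteration for tight spans of Dress (1989) and the Bellman function method for weighted martingales (Nazarov, Treil and Volberg, 1999). The reduction is proved in full below.

**Organization.** Section 2 states the main result and introduces crossovers. Section 3 develops the comparison with the flattened model. Section 4 assembles the sampler, and Section 5 gives the planar applications. Proofs are in the appendices.

**Notation.** The input is a simple graph with $n\ge4$ vertices, positive rational weights and at least one perfect matching. The integer $N\ge n$ bounds the input length and the inverse of the desired error. *Polynomial* means $N^{O(1)}$, and $\tilde O$ hides powers of $\log N$. Constants may depend on $\varepsilon$.

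Unmatched vertices are called *holes*. For a weighted graph $G$, let $Z_G(S)$ be the total weight of the matchings with hole set $S$, and let $Z_G=Z_G(\varnothing)$. We write $S+a$ and $S-a$ for insertion and deletion, and $\oplus$ for symmetric difference.

## 2 Sampling, counting and crossovers

We work on a randomized PRAM. A *counting oracle* returns $Z_G$ in one step, for any subgraph $G$ of the input equipped with positive rational weights of polynomial length.

**Theorem 1 (Sampling from counting).** *Fix $\varepsilon>0$. Given a counting oracle, a perfect matching can be sampled within total variation distance $1/N$ of the law proportional to $w$, in depth $\tilde O(n^\varepsilon)$ and with polynomial work.*

We say that a law *can be sampled in depth $\tilde O(d)$* if, for every constant $c$, an algorithm of this depth and polynomial work has error at most $N^{-c}$. An algorithm making polynomially many calls to such a sampler can be analyzed as if the calls were exact. Errors from rounding random choices are absorbed in the same way. A run that fails or exceeds its stated depth is stopped and counted as an error.

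### 2.1 Changing the activities

For positive *activities* $x=(x_v)$, the monomer–dimer measure on all matchings of a weighted graph is
$$\mu_x(M)\propto w(M)\prod_{v\text{ a hole of }M}x_v .$$

Fix $x,x'$ and put $\pi=\mu_x\otimes\mu_{x'}$. The *crossover* of a pair $(M,M')$ draws a new pair from $\pi$, conditioned on having the same multiset union $M\uplus M'$.

Each component of this union can be divided between the two matchings in at most two ways, and the choices are independent. The two choices on a cycle have equal weight. On a path, their weights differ by a factor $(x'_v/x_v)^{\pm1}$ for each endpoint $v$. A crossover can thus be performed in depth $\tilde O(1)$.

**Theorem 2 (Contraction).** *Let $\theta=1+1/3000$ and suppose $\theta^{-1}\le x'_v/x_v\le\theta$ for all $v$. If $(M,M')\sim\nu$ and $(\hat M,\hat M')$ is its crossover, then*
$$D_{\rm KL}\big(\mathrm{law}(\hat M)\,\|\,\mu_x\big)\le0.9\,D_{\rm KL}(\nu\,\|\,\pi).$$

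Applying crossovers along a binary tree of logarithmic height gives the following consequence.

**Corollary 1.** *Suppose the weights and activities have polynomial length, and all ratios $x'_v/x_v$ and $x_v/x'_v$ are polynomially bounded. Given polynomially many independent samples from $\mu_x$, one can sample $\mu_{x'}$ in depth $\tilde O(1)$.*

Both results are proved in Appendix A.

## 3 Blossoms and flattening

Multiplying each $w_{uv}$ by $s_us_v$, with $s_v>0$, preserves the law on perfect matchings. We call this *rescaling* and use it to make the blossoms visible in the weights. The proofs for this section are in Appendix B.

**Definition 1.** A weighted graph $G$ is *tight* if $Z_G>0$ and every vertex $a$ satisfies
$$\left(1-\tfrac1n\right)Z_G\le\max_{k\ne a}Z_G(\{a,k\})\le Z_G .$$

For an integer $j\ge0$, a *level-$j$ cluster* is a connected component of the spanning subgraph formed by the edges of weight at least $4^j$. We regard it as a weighted graph containing only those edges. Clusters of a tight graph play the role of blossoms.

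**Definition 2.** A weighted graph $D$ has property $\mathrm E(t)$ if, for all vertex sets $S$ and all vertices $a\notin S$,
$$\left(1-\tfrac1n\right)Z_D(S)\le\sum_{z\in S}Z_D(S+a-z)+nt\sum_{z\notin S+a}Z_D(S+a+z).\tag{1}$$
A graph is *balanced* if all its weights are at least one and, for each $j\ge0$, every level-$j$ cluster has property $\mathrm E(4^j)$.

**Lemma 1.** *A tight graph has property $\mathrm E(1)$. In a tight or balanced graph, any union of level-$i$ clusters is balanced after its weights are divided by $4^i$.*

Property (1) makes it expensive to place two holes in one heavy cluster.

**Lemma 2.** *Suppose $D$ has property $\mathrm E(1)$. If distinct $u,v\in S$ lie in the same level-$j$ cluster of $D$, then*
$$Z_D(S)\le3n^3\,4^{-j}\max_zZ_D\big((S-u)\oplus\{z\}\big).$$

This estimate allows us to choose a rescaling whose heavy edges split the graph.

**Proposition 1 (Centering).** *Let $G$ have $m\ge2$ vertices and $Z_G>0$. With the counting oracle, one can find in depth $\tilde O(1)$ and polynomial work a tight rescaling in which the edges of weight at least $16n^4$ form components with at most $m/2$ vertices.*

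### 3.1 The flattened model

Fix an integer $K\ge2$ and a balanced graph $H$ on $m$ vertices. Call a pair $(j,D)$ *large* if $j\ge1$ and $D$ is a level-$j$ cluster with more than $\max\{1,m/K\}$ vertices. The parent of a large pair $(j+1,D)$, for $j\ge1$, is the large pair at level $j$ containing it. The resulting forest has at most $K$ leaves, since their clusters are disjoint.

Let $\ell(v)$ be the number of large pairs containing $v$, and set
$$\ell(Y)=\sum_{v\in Y}\ell(v),\qquad T=2^{\#\{\text{large pairs}\}}.$$
The *piece* of $v$ is its cluster at level $\ell(v)+1$. The pieces partition the vertices, and $\ell$ is constant on each. Every piece has at most $\max\{1,m/K\}$ vertices. Dividing its weights by $4^{\ell(v)+1}$ gives a balanced graph, the *normalized piece*.

For $\Lambda\ge1$, a *$\Lambda$-field* is a positive function $\omega$ on vertex sets such that $\Lambda^{-1}\le\omega(S+v)/\omega(S)\le\Lambda$ whenever $v\notin S$. Given $\eta>0$, define
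$$Z[\omega]=\sum_S\omega(S)Z_H(S),\qquad
\tilde Z[\omega]=\sum_S\sum_{Y\subseteq S}\omega(S\setminus Y)\,\eta^{|Y|}2^{\ell(Y)}Z_H(S).\tag{2}$$
The second sum is the flattened model. It allows a new kind of hole, called *marked*, with activity $\eta2^{\ell(v)}$.

**Lemma 3.** *For $Y\subseteq S$ there is a set $S'$ with $|S'\oplus S|\le2|Y|$ and*
$$2^{\ell(Y)}Z_H(S)\le T(3n^3)^{|Y|}Z_H(S').$$
*It can be found with at most $|Y|$ rounds of counting queries.*

**Theorem 3 (Comparison).** *If $\omega$ is a $\Lambda$-field and $0<\eta\le(n\Lambda)^{-9}$, then*
$$\eta^{3K}\,T\,Z[\omega]\le\tilde Z[\omega]\le2T\,Z[\omega].\tag{3}$$

## 4 The sampler

After flattening, every edge outside the pieces has polynomially bounded weight relative to the activities at its endpoints. Corollary 1 can then join samples from the pieces. The proofs for this section are in Appendix C.

**Lemma 4 (Sampling the flattened model).** *Add edges of weight at most $\Lambda$ to a balanced graph $H$, where $\Lambda\ge1$. Let $x,\eta\in(0,1]$, with $\Lambda$ and $1/\eta$ polynomially bounded. Suppose we are given polynomially many independent samples from the monomer–dimer measure with unit activities on each normalized piece. Then the measure on the enlarged graph with activities $x+\eta2^{\ell(v)}$ can be sampled in depth $\tilde O(1)$.*

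The required samples do not depend on the added edges. We can therefore draw them in advance and regard them as part of the sampler's random seed.

**Lemma 5 (Correction).** *Let $P,Q$ be laws on $\{0,1\}^L$, with $L$ polynomial. Assume that:*

1. *under both laws, every conditional probability of the next bit lies in $[1/3,2/3]$;*
2. *$P(\sigma)\le2^dQ(\sigma)$ for every prefix $\sigma$;*
3. *in depth $\tilde O(1)$ and polynomial work, one can compute $P(\sigma)$ and sample $Q(\cdot\mid\sigma)$, using a seed whose law does not depend on $\sigma$.*

*Given polynomially many independent seeds, $P$ can be sampled in depth $\tilde O(d+1)$.*

Set $K=\lceil n^\varepsilon\rceil$. For $s\ge1$, consider the following statements about weighted subgraphs of the input with at most $s$ vertices and weights of polynomial length.

- $\mathsf P(s)$: if the graph has a perfect matching, its law on perfect matchings can be sampled in depth $\tilde O(K)$.
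- $\mathsf M(s)$: if the graph is balanced, its monomer–dimer measure with unit activities can be sampled in depth $\tilde O(K)$.

**Proposition 2.** *$\mathsf M(s)$ implies $\mathsf P(Ks)$.*

The algorithm centers the graph and samples noisy observations of its light edges, with the flattened model as the proposal $Q$. These observations determine the light edges with high probability. What remains splits into independent graphs of at most half the size.

**Proposition 3.** *$\mathsf M(s)$ and $\mathsf P(Ks)$ together imply $\mathsf M(Ks)$.*

This step needs a different argument, because the oracle does not compute monomer–dimer partition functions. We use the flattened model to find an approximately locally optimal hole set. We then sample from activities concentrated near that set and apply Corollary 1.

The statement $\mathsf M(1)$ is trivial. Applying the two propositions $\lceil1/\varepsilon\rceil$ times gives $\mathsf P(n)$, which is Theorem 1.

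*Remark 1.* Each application increases the exponents in the work and in the polylogarithmic factors. This is why the number of applications must remain constant.

## 5 Examples

Subgraphs of planar graphs are planar, and their weighted perfect matchings can be counted exactly in NC (Kasteleyn, 1967; Csanky, 1976; Vazirani, 1989). This implements the oracle.

**Corollary 2 (Planar perfect matchings).** *For every fixed $\varepsilon>0$, the perfect matchings of any planar graph with positive rational weights can be sampled in depth $\tilde O(n^\varepsilon)$, with polynomial work and error at most $1/N$.*

A zero-field Ising model assigns to $\tau\in\{-1,1\}^n$ a probability proportional to $\prod_{uv:\,\tau_u\ne\tau_v}\gamma_{uv}$, where the product is over edges. Arbitrary positive factors $\gamma_{uv}$ allow couplings of both signs at any temperature.

**Corollary 3 (Planar spin glasses).** *The same bounds hold for zero-field Ising models on planar graphs with positive rational edge factors.*

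Appendix D recalls the reduction, which is a version of that of Fisher (1966).

## A Proofs of Section 2

We first show that partial sums in the entropy chain rule are stable under a small change of measure.

Let $P$ be a positive probability measure on the leaves of a finite rooted tree, and let $g$ be a positive function on the leaves. Identify each node with the set of leaves below it. For a function $\Phi$ on nodes and an internal node $s$, put
$$\Delta_s\Phi=\sum_{s'\text{ child of }s}P(s')\Phi(s')-P(s)\Phi(s).$$
Let $a(s)=\mathbb E_P[g\mid s]$. For a set $A$ of internal nodes, define
$$F_A(P)=\sum_{s\in A}\Delta_s(a\log a),$$
and write $F(P)$ when $A$ contains all internal nodes. If $gP$ is a probability measure, then $F_A(P)$ is the contribution of $A$ to the chain rule for $D_{\rm KL}(gP\|P)$.

**Lemma 6.** *If $P'=rP$ is a probability measure with $|r-1|\le10^{-3}$, then, for the same function $g$,*
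$$F_A(P')\le4F_A(P)+\tfrac12F(P).$$

*Proof.* Let $h(s)=\mathbb E_P[r\mid s]$ and $b(s)=\mathbb E_P[rg\mid s]$. Then $(a,b,h)$ is a $P$-martingale with values in the convex set
$$\{a>0,\ |h-1|\le10^{-3},\ |b/a-1|\le10^{-3}\},$$
and $F_A(P')=\sum_{s\in A}\Delta_s\big(b\log(b/h)\big)$. Define
$$u=b/a,\qquad y=u-h,\qquad\psi(h)=1+50(h-1)^2,\qquad W=ay^2\psi(h).$$

Let dots denote derivatives along a straight line in $(a,b,h)$, and put $\gamma=\dot a/a$ and $\zeta=y\dot h$. Using $\ddot y=-2\gamma(\dot y+\dot h)$, we obtain
$$\ddot W/a=2\psi\dot y^2+4\psi'\dot y\zeta+100\zeta^2+(2y\psi'-4\psi)\gamma\zeta .$$
On our domain, $\psi\ge1$, $|\psi'|\le0.1$ and $|2y\psi'-4\psi|\le4.1$. Since $0.4|\dot y\zeta|\le\dot y^2+\zeta^2$ and $4.1|\gamma\zeta|\le\gamma^2/8+34\zeta^2$,
$$\ddot W\ge a\left(\dot y^2+\zeta^2-\gamma^2/8\right).$$
The second derivative of $a\log a$ is $a\gamma^2$. That of $b\log(b/h)$ is
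$$au\left(\gamma+\frac{\dot y-\zeta/h}{u}\right)^2\le4a(\gamma^2+\dot y^2+\zeta^2).$$

It follows that both
$$B=4W+\tfrac12a\log a\qquad\text{and}\qquad B+4a\log a-b\log(b/h)$$
are convex. Apply Jensen's inequality to the second function at the nodes of $A$, and to the first at the other nodes. This gives
$$F_A(P')\le4F_A(P)+\sum_s\Delta_sB .$$
Finally, $W$ is nonnegative at the root and zero at the leaves, so $\sum_s\Delta_sB\le F(P)/2$. ∎

*Proof of Theorem 2.* The output pair has law $g\pi$, where $g$ depends only on the multiset union. By data processing, $D_{\rm KL}(g\pi\|\pi)\le D_{\rm KL}(\nu\|\pi)$. By continuity we may assume $g>0$.

Reveal the output pair one component at a time. At each stage, a fresh fair coin decides which matching is player 1 and which is player 2. A question asks one player for the partner of a vertex, possibly "none". Start at the first unexplored vertex. As long as some reached vertex has an unknown partner for some player, ask the first such question in a fixed order.

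Condition on the earlier stages. The questions form a tree that is the same for both values of the coin. Let $P_+$ be the law of its leaf under $\pi$ when $\hat M$ is player 1, and let $P_-$ be the law in the other case.

Given the leaf, the pair on the unexplored vertices has the same product monomer–dimer law under $\pi$ in both cases. This has two consequences. First, $P_+/P_-\in[\theta^{-2},\theta^2]$, since only the endpoints of the new component contribute to the ratio. Second, the leaf laws under $g\pi$ are $g_0P_+$ and $g_0P_-$ for a common function $g_0$, since $g$ depends only on the union.

Let $F_1,F_2$ be the sums over the questions to the two players, formed with $g_0$. Lemma 6 gives
$$F_1(P_+)+F_2(P_-)\le4\big(F_1(P_-)+F_2(P_+)\big)+\tfrac12\big(F(P_+)+F(P_-)\big).$$
Write $D_{\rm KL}(g\pi\|\pi)=I+I'$, where $I$ and $I'$ are the chain-rule contributions of the questions to $\hat M$ and to $\hat M'$. Averaging the last display and summing over stages yields $I\le4I'+(I+I')/2$. Hence $I\le0.9(I+I')$.

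It remains to compare $I$ with the divergence of $\lambda=\mathrm{law}(\hat M)$. Let $q$ be the product of the conditional probabilities under $g\pi$ of the answers given by $\hat M$. Under $\pi$ the corresponding product is $\mu_x(\hat M)$, by independence. Therefore
$$D_{\rm KL}(\lambda\|\mu_x)-I=\mathbb E\log\frac{\lambda(\hat M)}q\le\log\mathbb E\frac{\lambda(\hat M)}q=0 .$$
The last expectation equals one because it sums the probabilities of all transcripts in another experiment. In that experiment, $\hat M\sim\lambda$ is drawn in advance, while the other matching answers with its conditional probabilities under $g\pi$. ∎

*Proof of Corollary 1.* Choose activities $x=x^0,\dots,x^J=x'$ with $J=O(\log N)$ and consecutive ratios in $[\theta^{-1},\theta]$.

Let $M_{0,t}$ be an input sample, and let $M_{j,0}=\varnothing$ for $j\ge1$. For $j\ge1$, define $M_{j,t+1}$ as the first output of the crossover, for activities $(x^j,x^{j-1})$, of independent copies of $M_{j,t}$ and $M_{j-1,t}$.

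The divergences $D_{j,t}=D_{\rm KL}(\mathrm{law}(M_{j,t})\|\mu_{x^j})$ satisfy
$$D_{0,t}=0,\qquad D_{j,0}\le D_*,\qquad D_{j,t+1}\le0.9(D_{j,t}+D_{j-1,t}),$$
where $D_*=\max_j\log(1/\mu_{x^j}(\varnothing))$ is polynomial. By induction, $D_{j,t}\le20^j(0.95)^tD_*$.

By Pinsker's inequality, some $t=O(\log N)$ gives any prescribed inverse-polynomial error. The computation is a binary tree of height $t$ and uses at most $2^t$ input samples. ∎

## B Proofs of Section 3

*Proof of Lemma 1.* Let $G$ be tight and let $D$ be a level-$j$ cluster. Fix $S\subseteq V(D)$ and $a\in V(D)\setminus S$. Choose $k$ with $Z_G(\{a,k\})\ge(1-1/n)Z_G$.

Take a matching $M$ of $D$ with holes $S$ and a matching $M'$ of $G$ with holes $\{a,k\}$. Follow their alternating path from $a$, starting with an edge of $M$. Stop at the first vertex $z$ where one of the following occurs, and exchange the two matchings along the traversed path.

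1. We arrive by an edge of $M'$ and $z\in S$. The new hole sets are $S+a-z$ and $\{z,k\}$.
2. We arrive by an edge of $M$ and $z=k$. The new hole sets are $S+a+z$ and $\varnothing$.
3. We arrive by an edge of $M$, and the edge $zz'\in M'$ is not in $D$. We also delete this edge, whose weight is less than $4^j$. The new hole sets are $S+a+z$ and $\{z',k\}$.

For fixed case, $z$ and $z'$, the operation is injective, because the traversed path is the component of $a$ in the new union. In each case the possible second matchings have total weight at most $Z_G$. Summing and dividing by $Z_G$ proves $\mathrm E(4^j)$. The same argument with $D=G$ has no third case and proves $\mathrm E(1)$.

Dividing all weights by $4^i$ turns $\mathrm E(t)$ into $\mathrm E(t/4^i)$, and turns level $i+j$ into level $j$. This proves the remaining assertion. ∎

*Proof of Lemma 2.* Follow a path from $u$ to $v$ with weights at least $4^j$, and stop at the first vertex of $S-u$. Write this path as $u=a_0,\dots,a_k$. Put $S_t=S-u+a_t$ for $t<k$, and let $Z^*$ be the maximum in the statement.

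Adding the edge $a_ta_{t+1}$ to a matching shows that
$$Z_D(X+a_t+a_{t+1})\le4^{-j}Z_D(X)\qquad(a_t,a_{t+1}\notin X).\tag{4}$$
In particular, $Z_D(S_{k-1})\le4^{-j}Z^*$.

For $t<k-1$, apply $\mathrm E(1)$ to $S_t$ and $a_{t+1}$. The term $z=a_t$ is $Z_D(S_{t+1})$. Every other term is bounded using (4) with $X=(S-u)\oplus\{z\}$. Hence
$$\left(1-\tfrac1n\right)Z_D(S_t)\le Z_D(S_{t+1})+n^24^{-j}Z^* .$$
Iterate and use $(1-1/n)^{-(n-1)}<3$. ∎

*Proof of Proposition 1.* Write $g(u,v)=Z_G(\{u,v\})/Z_G$ for $u\ne v$. Rescaling divides $g(u,v)$ by $s_us_v$.

*Step 1: making the graph tight.* Let $\beta=1+1/(2n)$ and $d(u,v)=\lceil\log_\beta g(u,v)\rceil\in\mathbb Z\cup\{-\infty\}$. Call an integer vector $p$ feasible if $p_u+p_v\ge d(u,v)$ for all $u\ne v$. Start with all entries equal to $\max\{0,\max d\}$, and repeat
$$p_a^*=\max_{k\ne a}\big(d(a,k)-p_k\big),\qquad p\leftarrow\big\lceil(p+p^*)/2\big\rceil .$$
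Each $p_a^*$ is finite because $Z_G>0$, and $p^*\le p$ by feasibility. Both $p_u+p_v^*$ and $p_u^*+p_v$ are at least $d(u,v)$, so the update preserves feasibility.

Since $p$ does not increase, $p^*$ does not decrease. Each gap $p_a-p_a^*$ is therefore at least halved, up to rounding. The initial gaps are polynomial, so all gaps are at most one after $O(\log N)$ iterations.

Rescaling by $s_v=\beta^{p_v}$ now gives a tight graph, because $\beta^{-2}\ge1-1/n$. If $g\le1$ initially, this procedure increases no weight.

*Step 2: centering.* Assume $G$ is tight. If no level-0 cluster has more than $m/2$ vertices, we are done. Otherwise let $i$ be the largest level with such a cluster, and call that cluster $B$.

Let $h(v)$ be the largest $j\le i$ for which $v$ lies in the level-$j$ cluster containing $B$, with $h(v)=0$ if there is none. Lemma 2 and tightness give
$$g(u,v)\le3n^3\,4^{-\min\{h(u),h(v)\}}.$$
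Thus rescaling by $s_v=2n^2\,2^i\,4^{-h(v)}$ leaves all two-hole ratios at most one.

An edge $uv$ with $u\in B$ receives weight $4n^4\,4^{-h(v)}w_{uv}$. If $v\notin B$, then $w_{uv}<4^{h(v)+1}$, and the new weight is below $16n^4$. If $v\in B$, the same conclusion holds unless $w_{uv}\ge4^{i+1}$.

Each component of edges with new weight at least $16n^4$ therefore lies outside $B$ or inside an old level-$(i+1)$ cluster. In both cases it has at most $m/2$ vertices. Applying Step 1 again restores tightness without increasing any weight. ∎

### B.1 Proofs of subsection 3.1

*Proof of Lemma 3.* Put
$$\phi(Y)=\sum_{(j,D)\text{ large}}\big(|Y\cap V(D)|-1\big)_+,$$
so that $2^{\ell(Y)}\le T2^{\phi(Y)}$.

While $\phi(Y)>0$, choose a large pair of maximal level $j$ containing two vertices $u,v\in Y$. The components of $H$ have property $\mathrm E(1)$, and $Z_H$ factorizes over them. Lemma 2 therefore gives a vertex $z$, found with one round of queries, such that
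$$Z_H(S)\le3n^3\,4^{-j}Z_H\big((S-u)\oplus\{z\}\big).$$
Replace $S$ by $(S-u)\oplus\{z\}$ and $Y$ by $Y\setminus\{u,z\}$. This preserves $Y\subseteq S$.

By maximality of $j$, the value of $\phi$ falls by at most $2j$. Hence $2^{\phi(Y)}Z_H(S)$ falls by a factor of at most $3n^3$. Each step shrinks $Y$ and changes at most two elements of $S$, which proves the claim. ∎

*Proof of Theorem 3.*

*Upper bound.* Fix $Y$ and apply Lemma 3 to each $S\supseteq Y$. A given $S'$ arises from at most $(n+1)^{2|Y|}$ sets $S$, and $\omega(S\setminus Y)\le\Lambda^{3|Y|}\omega(S')$. Consequently
$$\tilde Z[\omega]\le TZ[\omega]\sum_Y\big(3\eta n^3(n+1)^2\Lambda^3\big)^{|Y|}\le TZ[\omega]\,(1+12n^{-4})^n\le2TZ[\omega].$$

*Lower bound.* Partition the forest of large pairs into at most $K$ chains, by repeatedly taking a leaf together with all its ancestors not yet taken. Let $\ell_t(v)$ count the pairs containing $v$ in the first $t$ chains. Let $Z_t$ be the second sum in (2) with $\ell_t$ in place of $\ell$.

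Then $Z_0\ge Z[\omega]$, and the final $Z_t$ is $\tilde Z[\omega]$. It suffices to show that, if the next chain contains $s$ pairs,
$$Z_{t+1}\ge\eta^3\,2^sZ_t.\tag{5}$$

Let $(j+1,D)$ be the pair of smallest level in that chain, and let $a$ be a vertex of its leaf cluster. Then $\ell_t=j$ on $D$ and $\ell_{t+1}(a)=j+s$. Separating the edges of $D$ from the rest of a configuration gives
$$Z_t=\sum_{S\subseteq V(D)}Z_D(S)\,\Omega(S).$$
Here $\Omega(S)$ sums the weights of the other matching edges, the marks and the field, given that the edges of $D$ cover exactly $V(D)\setminus S$.

Put $\xi=\eta2^j$ and $\Gamma=6n2^j/\eta$. We claim that, for $z\in V(D)\setminus S$,
$$\xi\,\Omega(S)\le\Omega(S+z)\le\Gamma\,\Omega(S).\tag{6}$$
Terms of $\Omega(S+z)$ in which $z$ is marked contribute exactly $\xi\Omega(S)$. Terms in which $z$ is an unmarked hole contribute at most $\Lambda\Omega(S)$.

In the remaining terms, $z$ is covered by an edge $zz'$ not in $D$. Thus $4^i\le w_{zz'}<4^{i+1}$ for some $0\le i\le j$. The endpoints share a level-$i$ cluster, so $\ell_t(z')\ge i$. Deleting this edge and marking $z'$ produces a term of $\Omega(S)$, injectively for fixed $z'$. The ratio of the old weight to the new one is at most $4\cdot2^j/\eta$. Summing over $z'$ and using $\Lambda\le1/\eta$ proves (6).

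Now set
$$A=\sum_{S\not\ni a}Z_D(S+a)\,\Omega(S).$$
The configurations in which $a$ is marked contribute $\xi A$ to $Z_t$. Hence $Z_{t+1}\ge2^s\xi A$.

By (6), the terms of $Z_t$ with $a\in S$ sum to at most $\Gamma A$. To each other term, apply $\mathrm E(4^{j+1})$ and use $\Omega(S)\le\Gamma\Omega(S-z)$ or $\Omega(S)\le\Omega(S+z)/\xi$. We obtain
$$Z_t\le\left(\Gamma+2n\Gamma+\frac{2n^24^{j+1}}{\xi}\right)A\le26n^2\eta^{-2}\,\xi A\le\eta^{-3}\,\xi A .$$
This proves (5). ∎

## C Proofs of Section 4

*Proof of Lemma 4.* Unit activities on the normalized pieces correspond to activities $2^{\ell(v)+1}$ on the original pieces. Use Corollary 1 on their disjoint union to change these to $\hat x_v=n\Lambda2^{\ell(v)+1}$.

An edge $uv$ of $H$ that belongs to no piece has weight less than $4^{\min\{\ell(u),\ell(v)\}+1}$. Thus every such edge, and every added edge, satisfies
$$p_{uv}:=\frac{w_{uv}}{\hat x_u\hat x_v}\le n^{-2}.$$
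Take a sample on the pieces, add each of these edges independently with probability $p_{uv}/(1+p_{uv})$, and accept if the result is a matching. Acceptance has probability at least $1/2$, and the accepted law is $\mu_{\hat x}$ on the enlarged graph.

Trials can be run in parallel. A second application of Corollary 1 changes the activities to $x+\eta2^{\ell(v)}$. ∎

*Proof of Lemma 5.* Let $\beta$ be a sufficiently small inverse polynomial. Estimate the next-bit probabilities of $Q$ by running its sampler on a fixed list of independent seeds, using the same list for every prefix. Clip the estimates to $[1/3,2/3]$.

By Hoeffding's inequality and a union bound over fewer than $2^L$ prefixes, a polynomially long list makes all estimates correct within a factor $e^{\pm\beta/L}$, except with probability $\beta$. Fix such a list. Estimates are computed only when needed.

Starting from the empty prefix, repeat the following round.

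1. Given the current prefix $\sigma$, draw $O(\log(1/\beta))$ continuations from $Q(\cdot\mid\sigma)$, using fresh seeds.
2. Along each continuation, compute the running product $\hat r$ of the ratios between the next-bit probabilities of $P$ and the estimates for $Q$.
3. Cut the continuation when $\hat r$ first reaches or exceeds $4$, or when the string ends. At that point $\hat r\le8$.
4. Accept each cut continuation with probability $\hat r/8$, and append the first accepted one.

A round has depth $\tilde O(1)$. The possible cut strings partition the completions of $\sigma$. One trial proposes and accepts a given cut string $\sigma'$ with probability within a factor $e^{\pm\beta}$ of $P(\sigma'\mid\sigma)/8$. Each round therefore extends the prefix according to $P$, with error $O(\beta)$. The total error is $O(L\beta)$.

Every round that does not finish the string multiplies $P(\sigma)/Q(\sigma)$ by at least $4e^{-\beta}\ge2$. There are at most $d$ such rounds. ∎

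Both propositions use the following standard estimate.

**Lemma 7.** *Suppose $Z_G(S_0)>0$ and $Z_G(S_0\oplus\{u,v\})\le\lambda Z_G(S_0)$ for all distinct $u,v$. Then, for every vertex set $R$,*
$$Z_G(S_0\oplus R)\le(n\lambda)^{|R|/2}Z_G(S_0).$$

*Proof.* The left side vanishes if $|R|$ is odd, and the case $R=\varnothing$ is trivial. Otherwise fix $u\in R$ and superimpose matchings with hole sets $S_0\oplus R$ and $S_0$. The alternating path from $u$ ends at another vertex $v\in R$. Exchanging along it gives
$$Z_G(S_0\oplus R)\,Z_G(S_0)\le\sum_{v\in R-u}Z_G\big(S_0\oplus(R-u-v)\big)\,Z_G(S_0\oplus\{u,v\}).$$
The claim follows by induction. ∎

*Proof of Proposition 2.* Let $G$ have $m\le Ks$ vertices.

*Step 1: separating the light edges.* Apply Proposition 1. Let $i$ be minimal with $4^i\ge16n^4$, and divide all weights by $4^i$. Call an edge *light* if its weight is now below one.

The other edges form a spanning subgraph $H$. It is balanced by Lemma 1, and its components have at most $m/2$ vertices. Put $x=n^{-2}2^{-i}$. The two-hole ratios of $G$ are at most $4^i$, so Lemma 7 gives
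$$\sum_Sx^{|S|}Z_G(S)\le(1+n^{-3/2})^nZ_G\le2Z_G.\tag{7}$$

*Step 2: noisy observations.* Given a matching, generate $\rho$ independent bits for each light edge, each equal to the indicator of that edge with probability $2/3$. Choose $\rho=O(\log N)$ so that majority votes recover all the indicators with the required accuracy. List the bits in a fixed order.

Let $P$ be their law for a random perfect matching of $G$. For a prefix $\sigma$, let $b_e(\sigma)$ be the number of ones minus the number of zeros observed for $e$. The likelihood of $\sigma$ given any matching $M$ is
$$c(\sigma)\prod_{\text{light }e\in M}2^{b_e(\sigma)},$$
where $c(\sigma)$ is its likelihood when no light edge is present. Let $G_\sigma$ be obtained by multiplying each light weight by $2^{b_e(\sigma)}$. Then
$$P(\sigma)=c(\sigma)\,Z_{G_\sigma}/Z_G,$$
which can be computed with the oracle.

*Step 3: the proposal.* Set $\Lambda=2n2^\rho/x$ and $\eta=(n\Lambda)^{-9}$. Let $Q$ be the law of the observations for the monomer–dimer measure on $G$ with activities $x+\eta2^{\ell(v)}$, where $\ell$ is defined from $H$. Under both $P$ and $Q$, next-bit probabilities lie in $[1/3,2/3]$.

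Let $\omega_\sigma(S)$ be the monomer–dimer partition function, with activity $x$, of the graph on $S$ formed by the light edges of $G_\sigma$. Expanding at a new vertex $v$ gives
$$x\le\frac{\omega_\sigma(S+v)}{\omega_\sigma(S)}\le x+\frac{n2^\rho}{x},$$
so $\omega_\sigma$ is a $\Lambda$-field.

The sums $Z[\omega_\sigma]$ and $\tilde Z[\omega_\sigma]$ are the partition functions of $G_\sigma$ with activities $x$ and $x+\eta2^{\ell(v)}$, respectively. Theorem 3 and (7) yield
$$\frac{P(\sigma)}{Q(\sigma)}
=\frac{Z_{G_\sigma}}{Z_G}\cdot\frac{\tilde Z[\omega_\varnothing]}{\tilde Z[\omega_\sigma]}
\le\frac{2Z[\omega_\sigma]}{Z[\omega_\varnothing]}\cdot\frac{2TZ[\omega_\varnothing]}{\eta^{3K}TZ[\omega_\sigma]}
=4\eta^{-3K}.$$

*Step 4: sampling.* The normalized pieces of $H$ have at most $s$ vertices. Use $\mathsf M(s)$ to draw, in parallel, all the samples on them that will be needed.

Under the proposal, the matching conditioned on $\sigma$ follows the monomer–dimer measure on $G_\sigma$ with the same activities. Lemma 4 therefore samples $Q(\cdot\mid\sigma)$ in depth $\tilde O(1)$. Lemma 5, with $d=O(K\log N)$, samples $P$ in depth $\tilde O(K)$.

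Majority votes give the set of light edges of a random perfect matching. Given this set, the remaining edges form independent random perfect matchings of the components of $H$, with the vertices already covered removed. Restore the original weights on these graphs and recurse in parallel. There are at most $\log_2m$ generations, each with at most $m$ subproblems. ∎

*Proof of Proposition 3.* Let $H$ be balanced with at most $Ks$ vertices. Set $\eta=n^{-18}/2$, and let $\beta$ be a sufficiently small inverse polynomial.

*Step 1: a sample from the flattened model.* By $\mathsf M(s)$ and Lemma 4, we can sample the measure on $H$ with activities $1+\eta2^{\ell(v)}$. Mark each hole $v$ independently with probability $\eta2^{\ell(v)}/(1+\eta2^{\ell(v)})$. The disjoint sets $X,Y$ of unmarked and marked holes have law $f(X,Y)/\tilde Z[1]$, where
$$f(X,Y)=\eta^{|Y|}2^{\ell(Y)}Z_H(X\cup Y).$$
Theorem 3, applied at $\eta$ and at $2\eta$, gives $\mathbb E\,2^{|Y|}\le2\eta^{-3K}$. Thus $|Y|\le r$ except with probability $\beta$, for some $r=O(K\log N)$.

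Define the $n$-field $\omega_X(S)=n^{-|S\oplus X|}$. For every $S$ we have $\sum_X\omega_X(S)\le(1+1/n)^n<3$. It follows that
$$\mathbb E\left[\mathbf 1_{\{|Y|\le r\}}\frac{\tilde Z[\omega_X]}{f(X,Y)}\right]\le(n+1)^r\sum_X\frac{\tilde Z[\omega_X]}{\tilde Z[1]}\le3(n+1)^r .$$
By Markov's inequality and Theorem 3, with probability at least $1-2\beta$ we have both $|Y|\le r$ and
$$f(X,Y)\ge\frac{\beta\,\eta^{3K}}{3(n+1)^r}\,T\,Z[\omega_X].$$

*Step 2: local search.* Apply Lemma 3 to $Y\subseteq X\cup Y$. It gives a set $S'$ with $|S'\oplus X|\le3r$ and $f(X,Y)\le T(3n^3)^rZ_H(S')$. Hence
$$\omega_X(S')Z_H(S')\ge2^{-O(K\log^2N)}Z[\omega_X].$$
Starting from $S=S'$, toggle a pair of vertices whenever this at least doubles $\omega_X(S)Z_H(S)$. All pairs are tested in parallel.

This quantity never exceeds $Z[\omega_X]$, so the search stops after $O(K\log^2N)$ rounds. Its final set $S_0$ satisfies $Z_H(S_0)>0$ and
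$$Z_H(S_0\oplus\{u,v\})\le2n^2Z_H(S_0)\qquad(u\ne v).$$

*Step 3: restoring unit activities.* Give activity $N^4$ to the vertices of $S_0$ and $N^{-4}$ to all others. By Lemma 7, the probability that the hole set differs from $S_0$ in more than $d$ vertices is at most
$$\sum_{j>d}\big(n\sqrt{2n^3}\,N^{-4}\big)^j\le N^{-d}.$$
For any constant $d$, we can enumerate the hole sets within distance $d$ of $S_0$ and compute their weights with the oracle. Choose one with probability proportional to its weight, and use $\mathsf P(Ks)$ to sample a perfect matching of its complement.

This samples the measure with activities $N^{\pm4}$ to any prescribed inverse-polynomial accuracy. Draw in parallel the independent samples required by Corollary 1, choosing $d$ after their number has been fixed. The corollary then changes all activities to one. The total depth is $\tilde O(K)$. ∎

## D Proofs of Section 5

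*Proof of Corollary 3.* Treat each connected component with at least one edge separately. Add a vertex in each face and join it to every corner of that face, with edge factor one. This does not change the law of the original spins, and all faces become triangles.

Spin configurations modulo a global flip correspond bijectively to sets of disagreeing edges that meet every face in zero or two edges. Equivalently, each face has one or three agreeing edges.

In the dual graph, replace every vertex by a triangle of unit-weight edges. Give the edge dual to $e$ weight $1/\gamma_e$. The resulting graph is planar and has $O(n)$ vertices.

A perfect matching uses one or three dual edges at each triangle, and every such choice extends uniquely. Its weight is
$$\prod_{e\text{ agreeing}}\gamma_e^{-1}\;\propto\prod_{e\text{ disagreeing}}\gamma_e .$$
Sample a perfect matching by Corollary 2, choose one spin uniformly, and recover the others along a spanning tree. The embedding, the construction and the recovery can all be computed in NC. ∎
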